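\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}

\title{No Local Collapsing for Long-Time K\"ahler-Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

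\begin{abstract}
We extend Perelman's no local collapsing theorem to infinite time for the K\"ahler-Ricci flow on a compact K\"ahler manifold with semiample canonical bundle. For every $\delta>0$, the unnormalised flow at time $s$ is noncollapsed on all scales below $s^{-\delta}$, with a constant independent of $s$. No assumption is made on the singular fibres, and the statement is false for $\delta=0$. It follows that type IIb solutions with polynomial curvature growth have Calabi-Yau singularity models of Euclidean volume growth. We prove a similar estimate for Ricci-flat metrics along Calabi-Yau degenerations.
\end{abstract}

\maketitle

\section{Introduction}

A singularity of the Ricci flow is studied by rescaling around it and passing to a limit. For the limit to be a manifold of the same dimension, one needs a lower bound on the volume of small balls. At finite times this bound is Perelman's no local collapsing theorem \cite{Per}. His constant degenerates as time tends to infinity, which is where the last stage of the analytic minimal model program takes place.

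Let $X$ be a compact connected K\"ahler manifold of dimension $n$, and let $\omega(s)$ solve the unnormalised K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial}{\partial s}\omega(s)=-\Ric(\omega(s)),\qquad \omega(0)=\omega_0 .
\end{equation}
The normalised flow is $e^{-t}\omega(e^t-1)$. The solution exists for all $s\geq0$ exactly when $K_X$ is nef \cite{TiZ}. We assume that $K_X$ is semiample and write $m$ for the Kodaira dimension. The abundance conjecture asserts that nef implies semiample. Proofs have been announced for projective manifolds \cite{O1} and, assuming logarithmic Iitaka subadditivity, for K\"ahler manifolds \cite{O2}. We do not use them.

\begin{defn}
A long-time solution of \eqref{krf} is of \emph{type III} if $s\,|\Rm(\omega(s))|$ is bounded on $X\times[0,\infty)$, and of \emph{type IIb} otherwise.
\end{defn}

The type does not depend on $\omega_0$, by Y. Zhang \cite{Zh1} in the semiample case and Wondo-Z. Zhang \cite{WZ} in the nef case. Tosatti-Y.G. Zhang \cite{ToZ} determined the type in most cases, and Y. Zhang \cite{Zh2} completed the classification for projective $X$. The next problem is to describe the type IIb singularities themselves. Hamilton's construction of singularity models \cite{Ham} takes an injectivity radius estimate as a hypothesis, so the first question is whether these flows are noncollapsed at the scale of their curvature.

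This is known for $m=0$ by Cao \cite{Cao}, and for $m=n$ by B. Wang \cite{Wang}. For $0<m<n$, the flow is well understood away from the singular fibres of the Iitaka fibration \cite{TWY,HLT}, and its Gromov-Hausdorff limit was identified by Lee-Tosatti-J. Zhang \cite{LTZ}. Near the singular fibres, the volume estimate used in \cite{LTZ} is that of Guo-Phong-Song-Sturm \cite{GPSS}. In our normalisation it reads
\begin{equation}\label{old}
\Vol B_{\omega(s)}(x,r)\geq c_\varepsilon\, s^{m-n}\,(r/\sqrt s)^{\varepsilon}\,r^{2n}
\qquad(r\leq1\leq s,\ \ 0<\varepsilon<1).
\end{equation}
The constant in front of $r^{2n}$ decays like a power of $s$, however small $r$ is. We show that the loss is at most logarithmic, and that it disappears at polynomially small scales.

\begin{thm}\label{T1}
Let $X$ be a compact K\"ahler manifold with $K_X$ semiample, and let $\omega(s)$ solve \eqref{krf}. There is $c>0$ such that, for all $x\in X$ and $s\geq8$,
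\begin{align}
\Vol B_{\omega(s)}(x,r)&\geq c\,\min\Big\{1,\frac{\log(2/r)}{\log s}\Big\}^{n}\,r^{2n}
&&\text{if }0<r\leq1,\label{small}\\
\Vol B_{\omega(s)}(x,r)&\geq c\,\min\Big\{\Big(\frac{r^2}{\log s}\Big)^{n},\Big(\frac{r^2}{\log s}\Big)^{m}\Big\}
&&\text{if }1\leq r\leq\sqrt s.\label{large}
\end{align}
In particular, for every $\delta\in(0,1]$,
\begin{equation}\label{kappa}
\Vol B_{\omega(s)}(x,r)\geq c\,\delta^n r^{2n}\qquad\text{whenever }r\leq s^{-\delta}.
\end{equation}
\end{thm}

\begin{cor}\label{C1}
In the same setting, put $Q(s)=\max\{2,\sup_X|\Rm(\omega(s))|\}$. For $s\geq8$,
\begin{equation}\label{inj}
\inj(X,\omega(s))\geq \frac{c}{\sqrt{Q(s)}}\,\min\Big\{1,\frac{\log Q(s)}{\log s}\Big\}^{n}.
\end{equation}
If $Q(s)\geq s^\delta$ along a sequence of times tending to infinity, for some $\delta>0$, then the flow has a singularity model which is a complete, non-flat, Ricci-flat K\"ahler manifold with Euclidean volume growth. Moreover, if $s_i\to\infty$ and $Q_i\geq s_i^\delta$, then every smooth pointed limit of $(X,Q_i\,\omega(s_i))$ has Euclidean volume growth.
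\end{cor}

The method also applies to degenerations of complex structure. At finite Weil-Petersson distance, the Ricci-flat metrics in a polarised family are noncollapsed \cite{Tos}. At infinite distance they collapse; see \cite{SZ} for a class of examples. The next theorem covers all cases, including large complex structure limits.

\begin{thm}\label{T2}
Let $(\mathcal X,\theta)$ be a K\"ahler manifold, and let $\pi$ be a proper holomorphic map from $\mathcal X$ onto the unit disc which is a submersion over the punctured disc. Suppose that the fibres $X_y$, $y\neq0$, are connected of dimension $d$ with trivial canonical bundle. Let $\omega_y$ be the Ricci-flat metric in $[\theta|_{X_y}]$. There is $c>0$ such that, for all small $y\ne0$, all $x\in X_y$ and all $r\leq1$,
\[
\Vol B_{\omega_y}(x,r)\geq c\,\min\Big\{1,\frac{\log(2/r)}{\log(1/|y|)}\Big\}^{d}\,r^{2d}.
\]
\end{thm}

\begin{rem}
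On elliptic surfaces with a nodal fibre there is no uniform noncollapsing at any fixed scale (Section \ref{S4}), so some loss in \eqref{small} is necessary. We do not claim that the powers of the logarithm are optimal. We have not proved a uniform bound at scales $(\log s)^{-N}$, and Corollary \ref{C1} gives no singularity model when $Q$ grows more slowly than every power of $s$.
\end{rem}

The proof has two ingredients. The first is an inequality for the pointed Nash entropy of an arbitrary K\"ahler-Ricci flow, obtained from an auxiliary Monge-Amp\`ere flow driven by the conjugate heat kernel. The use of an auxiliary Monge-Amp\`ere equation together with the arithmetic-geometric mean inequality comes from Chen-Cheng \cite{CC} and Guo-Phong-Tong \cite{GPT}. The second is a Skoda inequality relative to the Iitaka fibration, with constants independent of $s$. Related estimates for one-parameter families are due to Di Nezza-Guedj-Guenancia \cite{DGG}, Y. Li \cite{Li} and J. Cao \cite{JC}. Here the base has any dimension and the singular fibres are arbitrary.

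Section \ref{S2} recalls the known estimates and proves the relative Skoda inequality. Section \ref{S3} proves the entropy inequality, Theorem \ref{T1} and Corollary \ref{C1}. Section \ref{S4} gives examples and proves Theorem \ref{T2}.

\section{Preliminary Results}\label{S2}

We write $\Delta=\tr_\omega\ddb$ and $R=\tr_\omega\Ric(\omega)$. For a closed real $(1,1)$-form $\theta$ we put $\theta_u=\theta+\ddb u$, and we call $u$ \emph{$\theta$-psh} if $\theta_u\geq0$. The positive constants $c,C$ may change from line to line.

\subsection{Estimates along the Flow}

Let $f:X\to Y\subset\PP^N$ be the Iitaka fibration. It has connected fibres, and its general fibre has dimension $d=n-m$. Let $\chi_Y$ be the multiple of the Fubini-Study form for which $\chi=f^*\chi_Y$ represents $2\pi c_1(K_X)$. Choose a volume form $\Omega$ with $\ddb\log\Omega=\chi$. Then
\[
\omega(s)=\omega_0+s\chi+\ddb\varphi(s),\qquad
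\frac{\partial\varphi}{\partial s}=\log\frac{\omega(s)^n}{(1+s)^m\,\Omega},\qquad\varphi(0)=0 .
\]
Song-Tian \cite{ST} (see also \cite[Section 2]{LTZ}) proved that on $X\times[0,\infty)$,
\begin{equation}\label{ST}
\Big|\frac{\partial\varphi}{\partial s}\Big|\leq C,\qquad
\tr_{\omega(s)}\chi\leq\frac{C}{1+s},\qquad |R|\leq\frac C{1+s}.
\end{equation}

Now consider any K\"ahler-Ricci flow on a compact manifold, and fix a point $(x,s)$. For $0<\tau\leq s$ let
\[
\nu_\tau=K\,\omega(s-\tau)^n
\]
be the conjugate heat kernel measure based at $(x,s)$. It is a probability measure with smooth positive density $K$, and $\partial_\tau\nu_\tau=(\Delta K)\,\omega^n$. In an integral against $\nu_\tau$, everything is evaluated at time $s-\tau$, and a dot denotes the forward time derivative. Thus
\begin{equation}\label{dual}
\frac{d}{d\tau}\int_X h\,d\nu_\tau=\int_X(\Delta h-\dot h)\,d\nu_\tau .
\end{equation}
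Since $K$ is smooth, this remains true if a time-independent quasi-psh function is added to $h$, with $\Delta h$ read as a measure. Define
\[
\NN(\tau)=-\int_X\log K\,d\nu_\tau-n\log\tau .
\]
Up to a dimensional constant and a factor of $2$ in time, this is the pointed Nash entropy of Hein-Naber \cite{HN}. We use two facts about it; see \cite[Sections 5 and 6]{Bam}.
\begin{enumerate}
\item[(E1)] $\NN(\tau)$ is non-increasing in $\tau$.
\item[(E2)] If $2r^2\leq s$ and $|R|\leq\frac12r^{-2}$ on $X\times[s-2r^2,s]$, then
\[
\Vol B_{\omega(s)}(x,r)\geq c(n)\,e^{\NN(2r^2)}r^{2n}.
\]
\end{enumerate}
We also use the following form of Jensen's inequality. For a probability measure $\nu$ with a positive density with respect to a volume form $\mu$, and for $\alpha>0$,
\begin{equation}\label{jensen}
\alpha\int |F|\,d\nu\leq\int\log\frac{d\nu}{d\mu}\,d\nu+\log\int e^{\alpha|F|}\,d\mu .
\end{equation}

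\subsection{Exponential Integrability on Submanifolds}

Let $(M,\theta)$ be a K\"ahler manifold. We consider compact connected complex submanifolds $Z$ of dimension $d\geq1$ which lie in a fixed compact subset of $M$ and have a fixed volume $v=\int_Z\theta^d$. In this subsection, integrals and measures of sets are taken with respect to $\theta^d$, and constants do not depend on $Z$.

Let $P(Z)\geq1$ be the least constant such that
\[
\int_Z h\leq P(Z)\int_Z|\nabla h|
\]
for all Lipschitz $h\geq0$ vanishing on a set of measure at least $v/2$. The point of the next lemma is that the exponent $\alpha$ does not depend on $P(Z)$.

\begin{lem}\label{Lsk}
There are $\alpha,C>0$ such that every smooth $\theta$-psh function $\psi$ on $Z$, with mean value $\psi_Z$, satisfies
\[
\int_Ze^{\alpha|\psi-\psi_Z|}\leq C\,P(Z)^2 .
\]
\end{lem}

\begin{proof}
\emph{Step 1.} Fix $\Lambda>0$. Let $g\geq0$ be smooth on $Z$ with $\ddb g\geq-S$, where $S\geq0$ is a smooth closed form cohomologous to $\Lambda\theta$. We claim that, with constants depending also on $\Lambda$,
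\begin{equation}\label{step1}
\int_Ze^{\alpha_1g}\leq C\exp\Big(C\int_Zg\Big).
\end{equation}
This is a version of Skoda's argument \cite{Sk}.

For $x\in Z$, take coordinates $z$ on $M$ centred at $x$, on a ball $\{|z|<1\}$ of uniform size. Put $u_x=\varepsilon\zeta\log|z|^2$, where $\zeta$ is a cut-off function equal to $1$ near $x$. For a uniform small $\varepsilon>0$,
\[
u_x\leq0,\qquad0\leq\theta_{u_x}\leq C\dist(x,\cdot)^{-2}\theta,\qquad e^{-u_x/2\varepsilon}\leq C\dist(x,\cdot)^{-1},
\]
where $\dist$ is the ambient distance.

On $Z$ put $\Theta_x=\sum_{j=0}^{d-1}\theta_{u_x}^j\wedge\theta^{d-1-j}$. This form has integrable coefficients. We have $\theta_{u_x}^d-\theta^d=\ddb(u_x\Theta_x)$ and $\theta_{u_x}^d\geq c\,\delta_x$; see \cite[Chapter III]{Dem}. Pairing with $g$ and using $g\geq0$ and $u_x\leq0$ gives
\[
c\,g(x)\leq\int_Zg+\int_Z(-u_x)\,S\wedge\Theta_x .
\]
The positive measure $S\wedge\Theta_x$ has mass $d\Lambda v$. By Jensen's inequality, for a suitable $\alpha_1>0$,
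\begin{align*}
e^{\alpha_1g(x)}&\leq Ce^{C\int g}\int_Ze^{-u_x/2\varepsilon}\,S\wedge\Theta_x\\
&\leq Ce^{C\int g}\int_Z\dist(x,\cdot)^{1-2d}\,S\wedge\theta^{d-1}.
\end{align*}
By Lelong's monotonicity formula, the part of $Z$ in an ambient ball of radius $\rho$ has measure at most $C\rho^{2d}$. Hence $\dist(\cdot,x')^{1-2d}$ has bounded integral over $Z$, uniformly in $x'$. Integrating in $x$ proves \eqref{step1}.

\emph{Step 2.} For $\lambda\in\mathbb R$ and $L\geq1$, consider the band $E=\{|\psi-\lambda|<L\}$. Let $\gamma(t)=\log(1+e^t)$ and $\Gamma=L\gamma((\psi-\lambda)/L)$. Then
\[
\theta_\Gamma=(1-\gamma')\theta+\gamma'\theta_\psi+\frac{\gamma''}{L}\sqrt{-1}\partial\psi\wedge\bar\partial\psi
\geq\frac cL\,\mathbf 1_E\,\sqrt{-1}\partial\psi\wedge\bar\partial\psi .
\]
Since $\int_Z\theta_\Gamma\wedge\theta^{d-1}=v$, it follows that
\begin{equation}\label{energy}
\int_E|\nabla\psi|^2\leq CL .
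\end{equation}
Fix a smooth function $b:\mathbb R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. The function $g=L\,b((\psi-\lambda)/L)$ satisfies
\[
\ddb g=b'(\theta_\psi-\theta)+\frac{b''}{L}\sqrt{-1}\partial\psi\wedge\bar\partial\psi\geq-C_0(\theta+\theta_\psi+\theta_\Gamma),
\]
where $C_0$ is an absolute constant. Also $\int g\leq L|E|$. Step 1 with $\Lambda=3C_0$ gives
\begin{equation}\label{band}
\big|\{|\psi-\lambda|\leq L/2\}\big|\leq C\exp\big(-\alpha_1L+CL|E|\big).
\end{equation}

\emph{Step 3.} Add a constant so that $0$ is a median of $\psi$. Fix a large integer $J$. The bands with $\lambda=L,3L,\dots,(2J-1)L$ are disjoint, so one of them has $|E|\leq v/J$. If $J$ is large, independently of $L$, the right side of \eqref{band} is at most $Ce^{-\alpha_1L/2}$ for this band.

The function $h=\min\{L,(\psi-\lambda+L/2)_+\}$ vanishes on $\{\psi\leq0\}$ and equals $L$ on $\{\psi\geq2JL\}$. By \eqref{energy}, \eqref{band} and Cauchy-Schwarz,
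\[
L\,|\{\psi\geq2JL\}|\leq P(Z)\int_Z|\nabla h|\leq CP(Z)\sqrt L\,e^{-\alpha_1L/4}.
\]
The bands centred at $-L,-3L,\dots$ give the same bound for $\{\psi\leq-2JL\}$. As $L\geq1$ is arbitrary, $\int_Ze^{\alpha|\psi|}\leq CP(Z)$ for $\alpha=\alpha_1/(16J)$. Jensen's inequality then gives $e^{\alpha|\psi_Z|}\leq CP(Z)$, and the lemma follows.
\end{proof}

For the fibres of a holomorphic map, $P(Z)$ grows at most polynomially.

\begin{lem}\label{LP}
Let $F:M\to\PP^N$ be a fixed holomorphic map, and put $k=\dim M-d$. Suppose that $Z$ is a fibre of $F$ and that $|\Lambda^kdF|\geq\eta$ on $Z$, where $0<\eta\leq1$. Then $P(Z)\leq C\eta^{-C}$.
\end{lem}

\begin{proof}
At each point of $Z$, some $k$ affine coordinates of $F$ have a Jacobian minor of size at least $c\eta$. By the implicit function theorem, in a polydisc about the point their level set is a graph of slope at most $C/\eta$ over a ball of radius $c\eta^2$ in $\CC^d$. The part of $Z$ in the polydisc is a closed $d$-dimensional submanifold of this graph, so it is the whole graph. Hence, for some $\rho\geq c\eta^C$, every intrinsic ball of radius $3\rho$ in $Z$ lies in a convex chart in which $\theta$ is Euclidean up to a factor $C\eta^{-C}$.

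Cover $Z$ by the $\rho$-balls about a maximal $\rho$-separated set. There are at most $C\eta^{-C}$ of them. Apply the Euclidean Poincar\'e inequality in the charts. On each ball, the $L^1$ distance from $h$ to its mean is at most $C\eta^{-C}\int_Z|\nabla h|$, and the means on two intersecting balls differ by at most the same amount. Since $Z$ is connected, summing along chains of balls gives a constant $h_0$ with
\[
\int_Z|h-h_0|\leq C\eta^{-C}\int_Z|\nabla h| .
\]
If $h$ vanishes on half of $Z$, the left side is at least $|h_0|v/2$. This proves the lemma.
\end{proof}

\subsection{A Relative Skoda Inequality}

The potential $\varphi(s)$ can have oscillation of order $s$. We show that this oscillation comes from the base, up to an error which is uniformly exponentially integrable.

\begin{prop}\label{Prel}
There are $A,\alpha,C>0$, depending only on $f$, $\chi$ and $\omega_0$, with the following property. For every $s\geq0$ and every smooth $(\omega_0+s\chi)$-psh function $\phi$ on $X$, there is an $(s+A)\chi$-psh function $\bar\phi$ such that
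\[
\int_Xe^{\alpha|\phi-\bar\phi|}\,\omega_0^n\leq C .
\]
\end{prop}

\begin{proof}
If $m=0$, apply Lemma \ref{Lsk} with $Z=X$ and take $\bar\phi$ constant. Assume $m\geq1$.

Let $\mu:Y'\to Y$ be a projective resolution. Choose a section $\sigma$ of some $\mathcal O_{\PP^N}(k)$, not identically zero on $Y$, such that over $Y^\circ=Y\setminus\{\sigma=0\}$ the variety $Y$ is smooth, $\mu$ is an isomorphism and $f$ is a submersion. Normalise $|\sigma|\leq1$. The smooth fibres $X_y$ have a common volume $v=\int_{X_y}\omega_0^d$. As in \cite{ST07}, consider the fibre average
\[
\phi_{\rm av}(y)=\frac1v\int_{X_y}\phi\,\omega_0^d,\qquad y\in Y^\circ .
\]

We first compare $\phi$ with $\phi_{\rm av}\circ f$. They agree over $Y^\circ$ if $d=0$, so let $d\geq1$. By the Nullstellensatz on the compact manifold $X$,
\[
\frac{\chi^m\wedge\omega_0^d}{\omega_0^n}\geq c\,|\Lambda^mdf|^2\geq c\,|\sigma\circ f|^{C}.
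\]
The restriction of $\phi$ to $X_y$ is $\omega_0$-psh. Lemmas \ref{Lsk} and \ref{LP} therefore give
\[
\int_{X_y}e^{\alpha|\phi-\phi_{\rm av}(y)|}\,\omega_0^d\leq C|\sigma(y)|^{-C}.
\]
Multiply by $|\sigma|^C$ and integrate against $\chi_Y^m$. With the previous inequality, this yields a fixed $C_1$ such that
\[
\int_Xe^{\alpha|\phi-\phi_{\rm av}\circ f|}\,|\sigma\circ f|^{C_1}\,\omega_0^n\leq C .
\]
A small negative power of $|\sigma\circ f|$ is integrable on $X$. After decreasing $\alpha$, H\"older's inequality removes the weight:
\begin{equation}\label{av}
\int_Xe^{\alpha|\phi-\phi_{\rm av}\circ f|}\,\omega_0^n\leq C .
\end{equation}

It remains to correct $\phi_{\rm av}$ by a fixed function. Pushing forward the inequality $(\omega_0+s\chi+\ddb\phi)\wedge\omega_0^d\geq0$ gives, on $Y^\circ$,
\begin{equation}\label{push}
\ddb\phi_{\rm av}\geq-s\chi_Y-\beta,\qquad\text{where }\beta=v^{-1}f_*(\omega_0^{d+1}).
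\end{equation}
Take a smooth modification $p:X'\to X$ on which $f$ lifts to a holomorphic map $f':X'\to Y'$. Then $\beta'=v^{-1}f'_*(p^*\omega_0^{d+1})$ is a closed positive $(1,1)$-current on $Y'$ which extends $\beta$.

The class $[\mu^*\chi_Y]$ is big. So for $A$ large, $A[\mu^*\chi_Y]-[\beta']$ contains a closed positive current $T$. Write
\[
\beta'+T=A\mu^*\chi_Y+\ddb\kappa,
\]
with $\kappa\leq0$ quasi-psh on $Y'$. On $Y^\circ$ we have $\ddb\kappa\geq\beta-A\chi_Y$. By \eqref{push}, the function
\[
\bar\phi=(\phi_{\rm av}+\kappa)\circ f
\]
is $(s+A)\chi$-psh on $f^{-1}(Y^\circ)$. It is bounded above, so it extends to an $(s+A)\chi$-psh function on $X$. In the same way, $\kappa\circ f$ extends to a quasi-psh function on $X$, and this function does not depend on $\phi$ or $s$. Thus $e^{-\alpha\kappa\circ f}$ is integrable for small $\alpha$ \cite{Sk}. Together with \eqref{av} and Cauchy-Schwarz, this proves the proposition.
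\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

\subsection{An Auxiliary Monge-Amp\`ere Flow}

The following inequality holds for every K\"ahler-Ricci flow on a compact manifold. Its left side adds up the collapsing over a range of scales. In our application, the right side is only of order $\log s$.

\begin{prop}\label{Pent}
Let $\theta$ be a K\"ahler form on $X$, put $V=\int_X\theta^n$, and let $0<\tau_0<\tau_1\leq s$. There is a smooth $\theta$-psh function $u$ with $\int_Xu\,\theta^n=0$ such that
\begin{equation}\label{ent}
n\int_{\tau_0}^{\tau_1}\big(Ve^{-\NN(\tau)}\big)^{1/n}\,\frac{d\tau}{\tau}
\leq\int_{\tau_0}^{\tau_1}\!\!\int_X\tr_\omega\theta\,d\nu_\tau\,d\tau-\int_Xu\,d\nu_{\tau_0}.
\end{equation}
\end{prop}

\begin{proof}
Put $a(\tau)=\tau^{-1}(Ve^{-\NN(\tau)})^{1/n}$. On the time interval $[s-\tau_1,s-\tau_0]$, solve
\begin{equation}\label{aux}
\dot w=a\log\frac{\theta_w^n}{VK\omega^n},\qquad\theta_w>0,\qquad w(s-\tau_1)=0 .
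\end{equation}
After a change of time variable, this is the parabolic Monge-Amp\`ere equation of \cite{Cao} with a smooth positive density that depends on time. The dependence on time adds only a bounded term to the equation for $\dot w$. Cao's estimates therefore give a smooth solution on the whole interval.

Consider the Monge-Amp\`ere energy
\[
\mathcal E(w)=\frac1{(n+1)V}\sum_{j=0}^n\int_Xw\,\theta_w^j\wedge\theta^{n-j}.
\]
Its time derivative is $V^{-1}\int_X\dot w\,\theta_w^n$. By \eqref{aux}, this is $a$ times the relative entropy of the probability measure $V^{-1}\theta_w^n$ with respect to $\nu_\tau$, so it is nonnegative. Integration by parts gives $\mathcal E(w)\leq V^{-1}\int_Xw\,\theta^n$. Hence the mean value of $w$ with respect to $\theta^n$ stays nonnegative. Let $u$ be $w(s-\tau_0)$ minus its mean value, so that $u\leq w(s-\tau_0)$.

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\theta_w$ with respect to $\omega$. Since $\lambda-a\log\lambda\geq a-a\log a$ for all $\lambda>0$,
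\[
\tr_\omega\theta_w-\dot w=\sum_i(\lambda_i-a\log\lambda_i)+a\log(VK)\geq na-na\log a+a\log(VK).
\]
Our choice of $a$ means exactly that $\int_X\log(VK)\,d\nu_\tau=n\log a$. By \eqref{dual},
\[
\frac d{d\tau}\int_Xw\,d\nu_\tau=\int_X(\tr_\omega\theta_w-\dot w-\tr_\omega\theta)\,d\nu_\tau\geq na-\int_X\tr_\omega\theta\,d\nu_\tau .
\]
Integrate over $[\tau_0,\tau_1]$. The left side gives $-\int_Xw\,d\nu_{\tau_0}$, which is at most $-\int_Xu\,d\nu_{\tau_0}$. This proves \eqref{ent}.
\end{proof}

\subsection{Potential Estimates}

We return to the setting of Theorem \ref{T1} and bound the right side of \eqref{ent}. Fix $x\in X$ and $s\geq8$. Constants are independent of both.

\begin{lem}\label{Lcrude}
If $1/s\leq\tau\leq s/2$, then
\[
\int_X\log\frac{d\nu_\tau}{\omega_0^n}\,d\nu_\tau\leq(2n+m)\log s+C .
\]
\end{lem}

\begin{proof}
The density of $\nu_s$ at $x'$ is the value at $(x,s)$ of the heat kernel based at $(x',0)$. By the maximum principle, it is bounded by the maximum of that heat kernel at time $1$, hence by $C$. So (E1) gives
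\[
\NN(\tau)\geq\NN(s)\geq-n\log s-C .
\]
By \eqref{ST}, $\omega(s-\tau)^n\leq Cs^m\omega_0^n$. The integral is thus at most $-\NN(\tau)-n\log\tau+m\log s+C$, and the lemma follows.
\end{proof}

\begin{lem}\label{Ltr}
If $1/s\leq\tau_0<\tau_1\leq s/2$, then
\[
\int_{\tau_0}^{\tau_1}\!\!\int_X\tr_\omega\omega_0\,d\nu_\tau\,d\tau\leq C(\tau_1+\log s).
\]
\end{lem}

\begin{proof}
Apply Proposition \ref{Prel} to $\varphi(s)$ to obtain $\bar\varphi$. For $s'\in[s/2,s]$ put $h(s')=\bar\varphi-\varphi(s')$. We have
\[
\Delta\bar\varphi\geq-(s+A)\tr_\omega\chi,\qquad-\Delta\varphi=\tr_\omega\omega_0+s'\tr_\omega\chi-n .
\]
So \eqref{ST} gives $\Delta h-\dot h\geq\tr_\omega\omega_0-C$ in the sense of measures. By \eqref{dual},
\[
\int_{\tau_0}^{\tau_1}\!\!\int_X\tr_\omega\omega_0\,d\nu_\tau\,d\tau\leq C\tau_1+\int_Xh\,d\nu_{\tau_1}-\int_Xh\,d\nu_{\tau_0}.
\]
Again by \eqref{ST}, $|h(s-\tau)|\leq|\bar\varphi-\varphi(s)|+C\tau$. Finally, \eqref{jensen}, Lemma \ref{Lcrude} and Proposition \ref{Prel} give
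\[
\int_X|\bar\varphi-\varphi(s)|\,d\nu_\tau\leq C\log s\qquad\text{for }\tau=\tau_0,\tau_1. \qedhere
\]
\end{proof}

\begin{prop}\label{Pmain}
If $1/s\leq\tau_0<\tau_1\leq s/2$ and $1\leq B\leq s$, then
\begin{equation}\label{main}
\int_{\tau_0}^{\tau_1}e^{-\NN(\tau)/n}\,\frac{d\tau}\tau\leq CB^{-m/n}(\tau_1+B\log s).
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition \ref{Pent} with $\theta=\omega_0+B\chi$. Its volume satisfies $V\geq cB^m$. By \eqref{ST}, $B\tr_\omega\chi\leq C$ at times in $[s/2,s]$. Lemma \ref{Ltr} then bounds the first term on the right of \eqref{ent} by $C(\tau_1+\log s)$.

Since $\theta\leq C_2B\omega_0$ for a fixed $C_2$, the function $u/(C_2B)$ is $\omega_0$-psh. The Skoda-Tian inequality \cite{Tian} gives
\[
\int_Xe^{\alpha(\sup u-u)/(C_2B)}\,\omega_0^n\leq C .
\]
As $u$ has mean zero, $-u\leq\sup u-u$. By \eqref{jensen} and Lemma \ref{Lcrude}, the second term on the right of \eqref{ent} is at most $CB\log s$.
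\end{proof}

\subsection{Proof of Theorem \ref{T1}}

\begin{proof}
On a bounded time interval the estimates follow from compactness, so we may assume that $s$ is large. By \eqref{ST}, there is $c_0\in(0,\frac14)$ such that (E2) applies to all $r\leq c_0\sqrt s$. Put $\tau=2r^2$.

Suppose first that $r\leq1$ and $\tau\geq1/s$. Take $B=1$, $\tau_0=\tau$ and $\tau_1=4$ in \eqref{main}. By (E1),
\[
e^{-\NN(\tau)/n}\log(4/\tau)\leq C\log s .
\]
If $\tau<1/s$, then (E1) and the case $\tau=1/s$ give $e^{-\NN(\tau)/n}\leq C$. Since $\log(4/\tau)\geq\log(2/r)$, in both cases
\begin{equation}\label{nash}
e^{\NN(2r^2)}\geq c\,\min\Big\{1,\frac{\log(2/r)}{\log s}\Big\}^n .
\end{equation}
Now (E2) gives \eqref{small}, and \eqref{kappa} is a special case.

Next suppose that $1\leq r\leq c_0\sqrt s$. Take $\tau_0=\tau$, $\tau_1=2\tau$ and $B=\max\{1,\tau/\log s\}$ in \eqref{main}. Since $\tau\leq B\log s$, we obtain
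\[
e^{-\NN(\tau)/n}\leq CB^{1-m/n}\log s,
\qquad\text{that is,}\qquad
\tau^ne^{\NN(\tau)}\geq c\,\Big(\frac{\tau}{\log s}\Big)^nB^{m-n}.
\]
By (E2), this is \eqref{large}. For $c_0\sqrt s\leq r\leq\sqrt s$, use the concentric ball of radius $c_0\sqrt s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
By Cheeger-Gromov-Taylor \cite{CGT}, a complete manifold of real dimension $2n$ with $|\Rm|\leq r^{-2}$ satisfies $\inj(x)\geq c(n)\,r^{1-2n}\Vol B(x,r)$. Taking $r=Q(s)^{-1/2}$ in \eqref{small} gives \eqref{inj}.

We may assume $\delta\leq1$. Let $s_i\to\infty$ and $Q_i\geq s_i^\delta$. For each fixed $r$ we have $rQ_i^{-1/2}\leq s_i^{-\delta/3}$ when $i$ is large. By \eqref{kappa}, in any smooth pointed limit of $(X,Q_i\,\omega(s_i))$, balls of every radius $r$ have volume at least $c\,\delta^nr^{2n}$.

Finally, suppose that $Q(s_i')\geq(s_i')^\delta$ with $s'_i\to\infty$. Let $(x_i,s_i)$ be a point where $|\Rm|$ attains its maximum $Q_i$ over $X\times[0,s_i']$. Then $s_i\to\infty$, and $Q_i=Q(s_i)\geq s_i^\delta$ for large $i$. The flows $Q_i\,\omega(s_i+Q_i^{-1}t)$, $t\leq0$, have curvature at most $1$. By \eqref{inj}, their injectivity radii at $t=0$ are bounded below. Hamilton's compactness theorem \cite{Ham} gives a complete ancient K\"ahler limit with $|\Rm|=1$ at the base point. It is scalar-flat by \eqref{ST}, hence Ricci-flat by the equation $\dot R=\Delta R+|\Ric|^2$. It has Euclidean volume growth by the previous paragraph.
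\end{proof}

\begin{rem}
For large $s$, the constant in \eqref{small} depends only on $X$ and the class $[\omega_0]$. To see this, run the proof with a fixed K\"ahler representative of the class as the reference form. When $B=1$ and $\tau_1=4$, the initial metric affects the right side of \eqref{main} only through an additive constant, and not through the coefficient of $\log s$.
\end{rem}

\section{Further Remarks}\label{S4}

We begin with two examples. Let $X\subset\PP^1\times\PP^n$ be a general hypersurface of bidegree $(3,n+1)$, with $n\geq2$. Then $K_X=\mathcal O(1,0)|_X$, so $m=1$ and $f$ is the projection to $\PP^1$. The map $f$ has nondegenerate critical points. The initial metric is arbitrary.

\begin{enumerate}
\item \textbf{Collapsing at a fixed scale.} Let $n=2$, and let $x$ lie on a smooth fibre $X_y$. By Tosatti-Weinkove-Yang \cite[Theorem 1.2]{TWY}, in the form recalled in \cite[Section 2]{LTZ}, the manifolds $(X,\omega(s),x)$ converge in the pointed $C^0$ sense to the flat product $X_y\times\CC$, where $X_y$ has area $\int_{X_y}\omega_0$. As $y$ approaches a critical value, the $j$-invariant tends to infinity while the area stays fixed. Hence the length $\ell(y)$ of the shortest closed geodesic tends to zero. A ball of radius $r$ in the product has volume at most $C\ell(y)r^3$. So for every fixed $r>0$,
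\[
\liminf_{s\to\infty}\ \inf_{x\in X}\Vol B_{\omega(s)}(x,r)=0 .
\]
Thus no uniform bound as in \eqref{kappa} holds at a scale independent of $s$.

\item \textbf{Polynomial curvature growth.} Let $n\geq3$. Let $p$ be a nondegenerate critical point of $f$, and put $h=z\circ f$ for a local coordinate $z$ at $f(p)$. By \eqref{ST}, for large $s$ the holomorphic function $h$ is defined on $B_{\omega(s)}(p,1)$, and $|\nabla h|^2\leq C/s$ there. Interior estimates for harmonic functions, on a local cover at scale $Q(s)^{-1/2}$, give
\[
|\nabla^2h|^2(p)\leq CQ(s)/s .
\]
At a critical point, the Hessian $(h_{jk})$ in fixed holomorphic coordinates does not depend on the metric. Let $(g_{j\bar k})$ be the matrix of $\omega(s)$ in these coordinates. By \eqref{ST}, $\det(g_{j\bar k})\leq Cs$, so at $p$
\[
\frac cs\leq\frac{|\det(h_{jk})|}{\det(g_{j\bar k})}\leq C|\nabla^2h|^n\leq C\Big(\frac{Q(s)}s\Big)^{n/2}.
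\]
Thus $Q(s)\geq cs^{1-2/n}$, and Corollary \ref{C1} applies to every solution on $X$.
\end{enumerate}

We finish by applying the method to Ricci-flat metrics, viewed as static solutions of \eqref{krf}.

\begin{proof}[Proof of Theorem \ref{T2}]
Put $T=\log(1/|y|)\geq1$. By the Nullstellensatz, $|d\pi|\geq c|y|^C$ on $X_y$. Lemmas \ref{Lsk} and \ref{LP} give
\begin{equation}\label{famsk}
\int_{X_y}e^{\alpha|\psi|}\,\theta^d\leq e^{CT}
\end{equation}
for every smooth $\theta$-psh function $\psi$ on $X_y$ with mean zero.

The coherent sheaf $\pi_*K_{\mathcal X}$ has generic rank one. So there is a holomorphic $(d+1)$-form $\Xi$ on $\mathcal X$ which, near the central fibre, vanishes at most on that fibre. By the Nullstellensatz again, the holomorphic volume form $\Xi/d\pi$ on $X_y$ has pointwise $\theta$-norm between $e^{-CT}$ and $e^{CT}$. The form $\omega_y^d$ is the constant multiple of its squared modulus with total mass $\int_{X_y}\theta^d$. Hence
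\begin{equation}\label{famvol}
\omega_y^d\leq e^{CT}\theta^d .
\end{equation}

Consider the static flow $\omega_y$. Put $\tau_0=2r^2\leq2$, $\tau_1=4$, and
\[
L=\log(4/\tau_0)\geq\log2,\qquad D=e^{-\NN(\tau_0)/d}.
\]
For the heat equation of a fixed metric, $\int\log K\,d\nu_\tau$ is non-increasing in $\tau$. At $\tau_0$ it equals $d\log D-d\log\tau_0$. By \eqref{jensen}, \eqref{famsk} and \eqref{famvol}, every $\psi$ as above satisfies
\begin{equation}\label{fampsi}
\int_{X_y}|\psi|\,d\nu_\tau\leq C\big(T+L+\log(1+D)\big)\qquad\text{for }\tau_0\leq\tau\leq\tau_1 .
\end{equation}

Write $\omega_y=\theta+\ddb\phi$ with $\phi$ of mean zero. Then $\tr_{\omega_y}\theta=d-\Delta\phi$, so by \eqref{dual},
\[
\int_{\tau_0}^{\tau_1}\!\!\int_{X_y}\tr_{\omega_y}\theta\,d\nu_\tau\,d\tau\leq4d+\int_{X_y}\phi\,d\nu_{\tau_0}-\int_{X_y}\phi\,d\nu_{\tau_1}.
\]
Insert this in Proposition \ref{Pent}, and apply \eqref{fampsi} to $\phi$ and to $u$. With (E1), we obtain
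\[
DL\leq C\big(T+L+\log(1+D)\big).
\]
Since $L\geq\log2$, the last term can be absorbed on the left when $D$ is large. Hence $D\leq C(1+T/L)$. As $L\geq\log(2/r)$, the theorem follows from (E2).
\end{proof}

\end{document}
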